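\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\E{{\mathcal E}}
\def\K{{\mathcal K}}
\def\N{{\mathcal N}}
\def\V{{\mathcal V}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\iso}{\xrightarrow{\sim}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\OG}{\mathrm{OG}}

\begin{document}
\title{Cubic fourfolds and spinor maps of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

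\begin{abstract}
For every $n\geq 2$, we construct the cubic fourfold of discriminant $2(n^2+n+1)$ directly from its associated K3 surface $S$ of Picard number one. Firstly, we prove that the cubic fourfold is a moduli space of maps from $S$ to the spinor variety $\OG(2n+1,4n+2)$. The same construction gives Fano manifolds in every dimension divisible by four. Secondly, we describe all lines on the cubic fourfold by vector bundles on $S$. Thirdly, we prove that the cubic fourfold is stably birational to a component of a rank two Brill-Noether locus for the hyperplane sections of $S$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and results}
The subject of this paper is the geometric relation between a special cubic fourfold and its associated K3 surface. Beauville and Donagi \cite{BD} attached to a Pfaffian cubic fourfold $X$ a K3 surface $S$ of degree $14$, and identified the Fano scheme $F(X)$ of lines with the Hilbert square $S^{[2]}$. Using Hodge theory, Hassett \cite{Has} showed that $F(X)$ is a Hilbert square for a general cubic fourfold of discriminant
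\[ d=2(n^2+n+1), \qquad n\geq 2. \]
The Pfaffian case is $n=2$. Farkas and Verra \cite{FV1}, \cite{FV2} studied the cases $n=3,4$ by means of rational scrolls. For general $n$, the relation between $X$ and $S$ is expressed by Hodge structures and by derived categories \cite{Kuz}, \cite{AT}, \cite{Add}. Ouchi \cite{Ou2} realized $S$ as a moduli space of stable objects in the Kuznetsov component of $X$, and deduced that the labeled automorphisms of $X$ are the polarized automorphisms of $S$.

It was expected that these cubic fourfolds are rational \cite{Kuz}, \cite{GS}, with $S$ appearing in the base locus of a rational parametrization. According to \cite{OAI}, a very general one is irrational when $d$ is large. So one has to look elsewhere for a geometric construction of $X$ from $S$. We give such a construction, uniformly in $n$. It goes in the direction opposite to \cite{Ou2}: the cubic fourfold is a moduli space attached to the K3 surface.

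Throughout the paper, we fix integers $n$ and $k$, and put
\begin{equation}\label{numbers}
n\geq 2,\qquad 0\leq 2k\leq n,\qquad r:=2n+1,\qquad g:=n^2+n+1+k.
\end{equation}
Let $S$ be a K3 surface with $\mathrm{Pic}(S)=\ZZ H$, where $H$ is ample and $H^2=2g-2$. For $k=1$, the degree of $S$ is $2(n^2+n+1)$, and Hodge theory attaches to $S$ a cubic fourfold $X(S)$ (Definition \ref{cubic}).

The spinor variety $\OG=\OG(r,2r)$ is one of the two connected components of the variety of $r$-dimensional isotropic subspaces for a non-degenerate quadratic form on $\CC^{2r}$. Its Picard group has an ample generator $\OO(1)$, and the determinant of the tautological quotient bundle is $\OO(2)$.

\begin{dfn}
A spinor map of $S$ is a morphism $f:S\to \OG$ such that $f^*\OO(1)\simeq\OO_S(H)$ and the pullback of the tautological quotient bundle is slope stable.
\end{dfn}

Our first result describes all spinor maps.

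\begin{thm}\label{main1}
The scheme of spinor maps of $S$ is a principal $\mathrm{PSO}(2r)$-bundle over a smooth connected projective variety $Y(S)$ of dimension $4k$. Moreover, the following hold.
\begin{itemize}
\item[(1)] If $k=0$, then $S$ has a spinor map, and it is unique up to $\mathrm{SO}(2r)$.
\item[(2)] If $k=1$, then $Y(S)$ is isomorphic to the cubic fourfold $X(S)$.
\item[(3)] If $k\geq1$, then $-K_{Y(S)}=3\lambda$ for an ample class $\lambda$.
\end{itemize}
\end{thm}

For $(n,k)=(2,0)$, we have K3 surfaces of genus seven, whose model in $\OG(5,10)$ is due to Mukai \cite{Muk2}. The varieties in (3) are members of the families of Fano manifolds found by Flapan, Macr\`i, O'Grady and Sacc\`a \cite{FMOS1}, \cite{FMOS2}.

Our second result extends the description of lines in \cite{BD} to all $n$. Let $Q$ be a stable bundle on $S$ with Mukai vector $(n+1,H,n)$. Every non-zero element of
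\[ P_Q:=\mathrm{Coker}\bigl(\Lambda^2H^0(S,Q)\to H^0(S,\Lambda^2Q)\bigr) \]
determines a point of $Y(S)$, by an explicit formula given in Subsection 4.2.

\begin{thm}\label{main2}
Let $k=1$. For every $Q\in M(n+1,H,n)$, the space $P_Q$ has dimension two, and $\PP(P_Q)$ is embedded in $X(S)$ as a line. The assignment $Q\mapsto \PP(P_Q)$ is an isomorphism
\[ M(n+1,H,n)\iso F(X(S)). \]
\end{thm}

Our third result concerns stable birational types. Let $B(S)$ be the reduced moduli space of pairs $(C,G)$, where $C\in|H|$ is a smooth curve and $G$ is a stable bundle of rank two on $C$ with
\[ \det G\simeq\omega_C,\qquad h^0(C,G)=r. \]
This is the relative version over $|H|$ of Mukai's non-abelian Brill-Noether locus \cite{Muk3}. Its expected dimension is $4g-3-r(r+1)/2$.

\begin{thm}\label{main3}
There is an irreducible component of $B(S)$, of the expected dimension, which is birational to $Y(S)\times\PP^{r(r-1)/2}$. In particular, for $k=1$ this component is stably birational to the cubic fourfold $X(S)$.
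\end{thm}

Irrational cubic threefolds can be stably rational \cite{TZ}, so it is natural to ask whether all $X(S)$ are stably rational. This question motivated the present work, and we do not settle it. Theorem \ref{main3} only turns it into a question about bundles on curves.

We comment on the ideas taken from earlier work. We realize $Y(S)$ as a component of the fixed locus of an involution on the moduli space $M(r,2H,r)$. Dualities of this kind were studied by Markman \cite{Mar1} and O'Grady \cite{OGr}; see also \cite{FMP}. Lagrangian embeddings of cubic fourfolds in symplectic eightfolds are due to Lehn, Lehn, Sorger and van Straten \cite{LLSvS} and to Ouchi \cite{Ou1}. We use the count of fixed components in \cite{FMOS1}, where bundles of rank two with canonical determinant appear in a singular degeneration. The formula for the canonical class of the Fano component is known from \cite{FMOS2}; we compute it again in order to decide which component parametrizes spinor maps. The new points are the interpretation of this smooth component by maps to the spinor variety, and its consequences in Theorems \ref{main2} and \ref{main3}.

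\subsection{Notation}
All varieties are defined over $\CC$, and cubic fourfolds are smooth. The projective space $\PP(P)$ parametrizes lines in a vector space $P$. The Mukai vector of a sheaf $E$ on $S$ is
\[ v(E)=(\rk E,\ c_1(E),\ \chi(E)-\rk E), \]
and the Mukai pairing is $((a,c,s),(a',c',s'))=cc'-as'-a's$. We put $(a,c,s)^\vee:=(a,-c,s)$. A sheaf on $S$ is called stable if it is torsion free and slope stable. The slope of a sheaf of rank $\rho$ with $c_1=mH$ is $m/\rho$. We write $M(w)$ for the moduli space of Gieseker semistable sheaves with Mukai vector $w$. If $m$ and $\rho>0$ are coprime, these sheaves are stable. For a variety $T$, the projection $S\times T\to T$ is denoted by $p$, and $p_!$ is the pushforward in K-theory. We fix a point $x\in S$.

\section{Symplectic manifolds and cubic fourfolds}
This section collects the known results that we use.

\subsection{Moduli spaces of sheaves}
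Let $w$ be a Mukai vector $(\rho,mH,s)$ with $m$ and $\rho>0$ coprime. We identify a class $a\in K_{\mathrm{top}}(S)$ with its Mukai vector in $H^*(S,\ZZ)$.

\begin{thm}[\cite{Muk1}, \cite{Yos}; see also \cite{HL}]\label{moduli}
A stable sheaf $E$ satisfies $v(E)^2\geq-2$. If $w^2=-2$, then $M(w)$ is a reduced point. If $w^2>0$, then $M(w)$ is a projective manifold of $K3^{[w^2/2+1]}$-type, and there is a Hodge isometry
\[ \theta:(w^\vee)^\perp\iso H^2(M(w),\ZZ) \]
such that $\theta(a)$ pulls back to $c_1(p_!(a\cdot\E))$ on the base of any family $\E$ of sheaves in $M(w)$.
\end{thm}

\subsection{Antisymplectic involutions}
The divisibility of a class $\lambda\in H^2(M,\ZZ)$ is the positive generator of the ideal $(\lambda,H^2(M,\ZZ))$.

\begin{thm}[\cite{FMOS1}]\label{two}
Let $M$ be a manifold of $K3^{[m]}$-type, and let $\mathcal L$ be an ample line bundle whose class $\lambda$ has square two and divisibility two. Let $\tau$ be the involution of $M$ with
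\begin{equation}\label{reflection}
\tau^*\alpha=-\alpha+(\alpha,\lambda)\lambda,\qquad \alpha\in H^2(M,\ZZ).
\end{equation}
Then $\Fix(\tau)$ has exactly two connected components. They are Lagrangian, and a lift of $\tau$ to $\mathcal L$ acts with opposite signs over the two components.
\end{thm}

The involution is determined by (\ref{reflection}), because $\Aut(M)$ acts faithfully on $H^2(M,\ZZ)$ (see \cite{Deb}).

\begin{thm}[\cite{LLSvS}, \cite{AL}, \cite{AG}; see also \cite{Deb}, \cite{FMOS1}]\label{eightfold}
Let $X$ be a cubic fourfold containing no plane. There is a manifold $Z(X)$ of $K3^{[4]}$-type with an ample class $\lambda_X$ of square two and divisibility two, such that $\lambda_X^\perp$ is Hodge isometric to $H^4_{\mathrm{prim}}(X,\ZZ)(-1)$. One component of the fixed locus of the involution (\ref{reflection}) is isomorphic to $X$.
\end{thm}

\subsection{The cubic fourfold attached to $S$}
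Let $k=1$. The vectors $(n+1,-H,n)$ and $(n,-H,n+1)$ have square two and product one. So they span a primitive sublattice $A\simeq A_2$ of $H^*(S,\ZZ)$, and the lattice $A^\perp(-1)$ is isometric to the primitive cohomology lattice of a cubic fourfold \cite{AT}. The algebraic Mukai lattice of $S$ has rank three and discriminant $d=2(n^2+n+1)\geq14$. Hence the period of $A^\perp$ lies on Hassett's divisor of discriminant $d$, and on no other Hassett divisor. The period map for cubic fourfolds is injective \cite{Voi}, and its image is the complement of the divisors of discriminants $2$ and $6$ \cite{Laz}, \cite{Loo}.

\begin{dfn}\label{cubic}
We denote by $X(S)$ the cubic fourfold such that $H^4_{\mathrm{prim}}(X(S),\ZZ)(-1)$ is Hodge isometric to $A^\perp$.
\end{dfn}

Since $d\neq8$, the cubic fourfold $X(S)$ contains no plane \cite{Has}.

\section{Stable bundles and duality}
From now on, $k$ is arbitrary as in (\ref{numbers}). We put
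\[ v:=(r,2H,r),\qquad M:=M(v). \]
We have $v^2=8k-2$, so $\dim M=8k$. In this section, we construct a regular involution of $M$. The assumptions (\ref{numbers}) are used through the inequalities
\[ g<(n+1)^2,\qquad 4k<r. \]

\subsection{Sheaves with small determinant}
We begin with two elementary lemmas. We will repeatedly use the following fact. If $E'\subset E$ has finite colength and $Q$ is locally free, then $\Ext^1(E/E',Q)=0$, so that
\begin{equation}\label{restrict}
\Ext^1(E,Q)\to\Ext^1(E',Q)\ \text{ is injective.}
\end{equation}

\begin{lem}\label{generated}
Let $V$ be a vector space.
\begin{itemize}
\item[(1)] If a torsion free sheaf $E$ is generically generated by global sections, then $c_1(E)=mH$ with $m\geq0$. If $m=0$, then $E$ is a trivial bundle.
\item[(2)] Let $R\subset V\otimes\OO_S$ be a saturated subsheaf with $H^0(R)=0$. Then every non-zero subsheaf of $R$ has $c_1=mH$ with $m\leq-1$. In particular, $R$ is stable if $c_1(R)=-H$.
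\end{itemize}
\end{lem}
\begin{proof}
(1) Take an injection $\OO_S^{\oplus\rk E}\to E$. Its determinant shows $m\geq0$. If $m=0$, it induces an isomorphism onto $E^{\vee\vee}$, so it is an isomorphism.

(2) We may assume that the subsheaf $R'$ is saturated, hence locally free. Its dual is generically generated by $V^*$, and it is not trivial since $H^0(R')=0$. Now apply (1).
\end{proof}

\begin{lem}\label{primitive}
Let $E$ be a stable sheaf with $v(E)=(\rho,H,s)$ and $\rho\geq n+1$. Then $s\leq n$ and $h^0(E)\leq\rho+n$.
\end{lem}
\begin{proof}
The inequality $v(E)^2\geq-2$ reads $\rho s\leq g$, so $s\leq n$. Stability gives $H^2(E)=0$. If $H^1(E)=0$, then $h^0(E)=\rho+s$ and we are done.

Otherwise, Serre duality gives a non-split extension
\[ 0\to\OO_S\to\widetilde E\to E\to0. \]
Suppose that $\widetilde E$ has a subsheaf of smaller rank and positive slope. By the stability of $E$, it maps isomorphically onto a subsheaf of finite colength in $E$, which contradicts (\ref{restrict}). So $\widetilde E$ is stable. We have $h^0(\widetilde E)=h^0(E)+1$ and $h^1(\widetilde E)=h^1(E)-1$, and we conclude by induction on $h^1(E)$.
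\end{proof}

\subsection{The involution}
We first show that all sheaves in $M$ have the same cohomological behavior.

\begin{lem}\label{vanishing}
If $E$ is a stable sheaf with $v(E)=(r,2H,s)$ and $s\geq r-1$, then $H^1(E)=0$.
\end{lem}
\begin{proof}
Otherwise there is a non-split extension $0\to\OO_S\to\widetilde E\to E\to0$, with $v(\widetilde E)=(2n+2,2H,s+1)$.

We claim that $\widetilde E$ is slope semistable. Let $D\subset\widetilde E$ have slope greater than $1/(n+1)$, and write $c_1(D)=mH$. Its image $D'\subset E$ has $c_1(D')=m'H$ with $m'\geq m$. If $m=1$, then $\rk D\leq n$. So $D'$ has slope at least $1/n>2/r$, which is impossible. If $m\geq2$, the stability of $E$ shows that $m=m'=2$ and that $D'$ has finite colength. Then $\rk D\leq r$, so $D\simeq D'$, and this contradicts (\ref{restrict}). The claim follows.

Since $v(\widetilde E)^2\leq 8k-2-2r<-2$, the sheaf $\widetilde E$ is not stable. Hence it is an extension of two stable sheaves with Mukai vectors $(n+1,H,s_1)$ and $(n+1,H,s_2)$. By Lemma \ref{primitive}, we get $r\leq s+1=s_1+s_2\leq2n$, a contradiction.
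\end{proof}

\begin{prop}\label{kernel}
Every $E\in M$ is a globally generated vector bundle with $h^0(E)=2r$ and $H^1(E)=H^2(E)=0$. The bundle $K_E$ defined by
\begin{equation}\label{evaluation}
0\to K_E\to H^0(E)\otimes\OO_S\to E\to0
\end{equation}
is stable.
\end{prop}
\begin{proof}
If $E^{\vee\vee}/E$ has length $j$, then $v(E^{\vee\vee})^2=8k-2-2rj$. As $E^{\vee\vee}$ is stable, we obtain $j=0$. The cohomology of $E$ is given by stability and Lemma \ref{vanishing}. The same lemma applies to the kernel of any surjection $E\to\OO_y$ with $y\in S$. So $H^0(E)\to H^0(\OO_y)$ is non-zero for every such surjection, and $E$ is globally generated.

Put $V:=H^0(E)$. The bundle $K_E$ has rank $r$, determinant $-2H$ and no sections. Suppose that a saturated subsheaf $R\subset K_E$ has slope greater than $-2/r$. By Lemma \ref{generated} (2), $R$ is a stable bundle with $c_1(R)=-H$ and $\rk R\geq n+1$. Let $W\subset V$ be the smallest subspace with $R\subset W\otimes\OO_S$. Then $W^*$ injects into $H^0(R^\vee)$, so $\dim W\leq\rk R+n$ by Lemma \ref{primitive}.

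The image $I$ of $W\otimes\OO_S\to E$ is a non-zero quotient of $(W\otimes\OO_S)/R$. Thus $I$ is globally generated of rank at most $n$. Since $1/n>2/r$, we have $c_1(I)=0$, and $I$ is trivial by Lemma \ref{generated} (1). This gives a non-zero linear form on $W$ vanishing on $R$, contrary to the choice of $W$.
\end{proof}

We have $v(K_E^\vee)=v$. By Proposition \ref{kernel} and base change, we obtain a morphism
\[ \tau:M\to M,\qquad E\mapsto K_E^\vee. \]
The dual of (\ref{evaluation}) gives an injection $H^0(E)^*\to H^0(K_E^\vee)$, which is bijective by a dimension count. So the dual of (\ref{evaluation}) is the sequence (\ref{evaluation}) for $\tau(E)$, and $\tau^2=\mathrm{id}_M$.

\section{Spinor maps}
In this section, we identify the moduli space of spinor maps with one component of $\Fix(\tau)$, and prove Theorem \ref{main1} except for (2).

\subsection{Self-dual bundles}
Let $E\in M$ and $V=H^0(E)$. By (\ref{evaluation}) and its dual, $\Hom(E,\tau(E))$ is the space of bilinear forms on $V$ which vanish on every fiber of $K_E$. This space is zero if $\tau(E)\not\simeq E$. If $\tau(E)\simeq E$, it is spanned by a non-degenerate form $b_E$. Since the space is preserved by transposition, $b_E$ is symmetric or skew-symmetric.

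\begin{dfn}
A point $E\in\Fix(\tau)$ is of orthogonal type if $b_E$ is symmetric, and of symplectic type otherwise. We denote the locus of points of orthogonal type by $Y(S)$.
\end{dfn}

The type is locally constant. So $Y(S)$ is a union of connected components of the smooth projective variety $\Fix(\tau)$.

\begin{prop}\label{maps}
The scheme of spinor maps is a principal $\mathrm{PSO}(2r)$-bundle over $Y(S)$. For $E\in\Fix(\tau)$ and $V=H^0(E)$, we have
\[ T_E\Fix(\tau)=
\begin{cases}
H^0(\Lambda^2E)/\mathfrak{so}(V) & \text{if $E$ is of orthogonal type,}\\
H^0(\mathrm{Sym}^2E)/\mathfrak{sp}(V) & \text{if $E$ is of symplectic type.}
\end{cases} \]
\end{prop}
\begin{proof}
Let $\mathcal R$ be the scheme of subbundles $K\subset\CC^{2r}\otimes\OO_S$ such that $H^0(K)=0$ and the quotient $E$ belongs to $M$. It is open in the scheme of morphisms from $S$ to the Grassmannian. By Proposition \ref{kernel}, it is a principal $\mathrm{PGL}(2r)$-bundle over $M$, and its tangent sequence is
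\begin{equation}\label{tangent}
0\to\mathfrak{pgl}(2r)\to\Hom(K,E)\to T_EM\to0.
\end{equation}
Fix a non-degenerate symmetric form on $\CC^{2r}$. Then $K\mapsto K^\perp$ is an involution of $\mathcal R$ covering $\tau$. Its fixed scheme is smooth and consists of the isotropic subbundles, so its tangent space is $H^0(\Lambda^2E)$. Taking invariants in (\ref{tangent}), we obtain the first formula, and we see that this fixed scheme is smooth over $Y(S)$. A skew-symmetric form gives the second formula.

The fiber of the fixed scheme over $E\in Y(S)$ consists of the isomorphisms $\CC^{2r}\simeq H^0(E)$ which preserve the forms up to a scalar, taken modulo scalars. It is a torsor under $\mathrm{PO}(2r)$. The part for which the fibers of $K$ lie in the chosen component $\OG$ is a torsor under $\mathrm{PSO}(2r)$. The corresponding morphisms $f:S\to\OG$ satisfy $f^*\OO(2)\simeq\det E\simeq\OO_S(2H)$, so they are spinor maps.

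Conversely, a spinor map gives an exact sequence
\[ 0\to E^\vee\to\CC^{2r}\otimes\OO_S\to E\to0, \]
where $E$ is stable and $c_1(E)=2H$. The sequence shows that $\ch_2(E)=0$, so $v(E)=v$. Stability gives $H^0(E^\vee)=0$. Hence the spinor map is a point of $\mathcal R$.
\end{proof}

\begin{lem}\label{universal}
For every component $F$ of $\Fix(\tau)$, there is a universal bundle $\E$ on $S\times F$. The forms $b_E$ define a pairing $\V\otimes\V\to\N$, where $\V=p_*\E$ and $\N$ is a line bundle on $F$.
\end{lem}
\begin{proof}
There is a universal bundle $\E$ twisted by a class $\alpha\in\mathrm{Br}(F)$. Its restriction $\E_x$ to $\{x\}\times F$ has rank $r$, so $\alpha^r=1$. Let $\K$ be the kernel of $p^*p_*\E\to\E$. Then $p_*\mathcal Hom(\E,\K^\vee)$ is an $\alpha^{-2}$-twisted line bundle, so $\alpha^2=1$. As $r$ is odd, $\alpha$ is trivial. We take for $\N$ the dual of this line bundle.
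\end{proof}

\subsection{Construction of spinor maps}
Let $\mathcal L$ be the line bundle on $M$ with fibers
\[ \mathcal L_E=(\det E_x)^{\otimes2}\otimes\det H^0(E)^{*}. \]
It is well defined, since scalar automorphisms of $E$ act trivially on this line. Put $\lambda:=c_1(\mathcal L)$.

The Mukai vector $(n+1,H,n)$ has square $2k\geq0$, so $M(n+1,H,n)$ is not empty \cite{Yos}. Take $Q\in M(n+1,H,n)$ and put $W:=H^0(Q)$. By Lemma \ref{primitive}, applied to $Q^{\vee\vee}$ and to $Q$, the sheaf $Q$ is locally free and $\dim W=r$.

The image of $W\otimes\OO_S\to Q$ has more sections than its rank. It has positive slope by Lemma \ref{generated} (1), so it has finite colength by the stability of $Q$. Dualizing, we get an exact sequence
\begin{equation}\label{N}
0\to Q^\vee\to W^*\otimes\OO_S\to N\to0,
\end{equation}
where $N$ is torsion free, $v(N)=(n,H,n+1)$ and $\Hom(N,\OO_S)=0$. By Lemma \ref{generated} (1), every non-zero torsion free quotient of $N$ has positive slope. Since $c_1(N)=H$, the sheaf $N$ is stable.

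We regard $\beta\in H^0(\Lambda^2Q)$ as a skew-symmetric map $Q^\vee\to Q$, and define
\[ E_\beta:=\bigl(Q\oplus(W^*\otimes\OO_S)\bigr)\big/\{(\beta(\varphi),\varphi)\mid\varphi\in Q^\vee\}. \]
This is an extension
\begin{equation}\label{extension}
0\to Q\to E_\beta\to N\to0.
\end{equation}

\begin{prop}\label{linear}
We have $\dim P_Q\geq k+1$. The assignment $\beta\mapsto E_\beta$ induces a morphism $\PP(P_Q)\to Y(S)$, and the pullback of $\mathcal L$ is $\OO(1)$.
\end{prop}
\begin{proof}
Let $\psi^2$ be the second Adams operation. Riemann-Roch gives $\chi(Q\otimes Q)=4n(n+1)+2k$ and $\chi(\psi^2Q)=2n-2$. Therefore
\begin{equation}\label{euler}
\chi(\Lambda^2Q)-\dim\Lambda^2W=(2n^2+n+k+1)-n(2n+1)=k+1.
\end{equation}
Since $\Hom(Q,Q^\vee)=0$, we have $H^2(\Lambda^2Q)=0$. This proves the inequality.

By (\ref{N}), the extension (\ref{extension}) splits if and only if $\beta$ lies in the image of $W\otimes W\to H^0(Q\otimes Q)$. As $\beta$ is skew-symmetric, this means that its class in $P_Q$ is zero. So $P_Q$ embeds in $\Ext^1(N,Q)$.

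Assume that (\ref{extension}) does not split, and let $D\subset E_\beta$ have slope greater than $2/r$. A subsheaf of $Q$ or $N$ with positive slope has finite colength. It follows that $c_1(D)=H$ and $\rk D\leq n$, and then that $D$ maps isomorphically onto a subsheaf of finite colength in $N$. This contradicts (\ref{restrict}). Hence $E_\beta\in M$.

The natural map $W\oplus W^*\to H^0(E_\beta)$ is injective, so it is an isomorphism. Under this identification,
\[ K_{E_\beta}=\{(w,\varphi)\in(W\otimes\OO_S)\oplus Q^\vee\mid\bar w=\beta(\varphi)\}, \]
where $\bar w$ is the image of $w$ in $Q$. Since $\beta$ is skew-symmetric, the symmetric form $\varphi(w')+\varphi'(w)$ on $W\oplus W^*$ vanishes on $K_{E_\beta}$. Thus $E_\beta\in Y(S)$.

The extensions (\ref{extension}) form a family
\begin{equation}\label{family}
0\to Q\boxtimes\OO(1)\to\E\to N\boxtimes\OO\to0
\end{equation}
on $S\times\PP(P_Q)$. The degree of $\mathcal L$ on this family is $2\rk Q-h^0(Q)=1$.
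\end{proof}

\subsection{The two fixed components}
In this subsection, we assume $k\geq1$.

\begin{lem}\label{lambda}
The class $\lambda$ is ample, of square two and divisibility two. The involution $\tau$ satisfies (\ref{reflection}).
\end{lem}
\begin{proof}
We have $\lambda=\theta(u)$, where $u=2v(\OO_x)-v(\OO_S)=(-1,0,1)$. Thus $\lambda^2=2$. Since $u\equiv v^\vee$ modulo $2$, the divisibility is two.

To compute $\tau^*$, we pull back to a Severi-Brauer variety over $M$ which carries a universal bundle $\E$. This pullback is injective on rational cohomology. Put $\V=p_*\E$. The family $\K^\vee$ has the class $\V^\vee-\E^\vee$, and $p_!$ commutes with taking duals. So, for $a\in(v^\vee)^\perp$,
\[ \tau^*\theta(a)=-\chi(a)c_1(\V)+c_1(p_!(a^\vee\cdot\E))=\theta\bigl(a^\vee-\chi(a)v(\OO_S)\bigr). \]
If $a=(a_0,c,a_2)$, the last argument is $(-a_2,-c,-a_0)=-a+(a,u)u$. This proves (\ref{reflection}).

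The $\tau$-invariant lattice is therefore $\ZZ\lambda$, and it contains an ample class. So $\lambda$ or $-\lambda$ is ample, and Proposition \ref{linear} excludes $-\lambda$.
\end{proof}

\begin{prop}\label{connected}
One component of $\Fix(\tau)$ is of orthogonal type and the other is of symplectic type. In particular, $Y(S)$ is connected of dimension $4k$.
\end{prop}
\begin{proof}
Let $V=H^0(E)$ and $K=K_E$. The isomorphism $\det V\simeq\det K_x\otimes\det E_x$ gives
\[ \mathcal L_{\tau(E)}=(\det K_x^*)^{\otimes2}\otimes\det V\simeq\mathcal L_E. \]
This is an isomorphism $\tau^*\mathcal L\simeq\mathcal L$, so it is a constant multiple of a lift of $\tau$. At a fixed point $E$, it acts on $\mathcal L_E$ by a scalar which depends only on the isomorphism class of the triple $(V,b_E,K_x)$. By Witt's theorem, there is one such isomorphism class for each type. So the scalar depends only on the type. By Lemma \ref{lambda} and Theorem \ref{two}, there are exactly two components, and their scalars are different.
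\end{proof}

\begin{prop}\label{canonical}
Let $F$ be a component of $\Fix(\tau)$. In $H^2(F,\mathbb Q)$, we have $c_1(T_F)=3\lambda$ if $F$ is of orthogonal type, and $c_1(T_F)=-3\lambda$ if $F$ is of symplectic type.
\end{prop}
\begin{proof}
Take $\E$, $\V$ and $\N$ as in Lemma \ref{universal}, so that $\K\simeq\E^\vee\otimes\N$. In rational K-theory, put $\E':=\E\otimes\N^{-1/2}$ and $\V':=\V\otimes\N^{-1/2}$. Since $\V'$ is self-dual, we have $c_1(\V')=0$. Hence $\lambda=2c_1(\E'_x)$. The Grothendieck-Riemann-Roch theorem gives
\[ c_1(p_!\psi^j\E')=j^3p_*\ch_3(\E')+2j\,c_1(\E'_x)=j^3p_*\ch_3(\E')+j\lambda. \]
For $j=1$, the left hand side is $c_1(\V')=0$. So $p_*\ch_3(\E')=-\lambda$, and
\[ c_1(p_!\psi^2\E')=-6\lambda. \]

By (\ref{evaluation}), we have $\Ext^2(K_E,E)=0$ and $\Ext^1(K_E,E)\simeq\Ext^2(E,E)$. So the trace trivializes the line bundle $R^1p_*(\E\otimes\E\otimes\N^{-1})$. Each of its symmetric and skew-symmetric parts is then trivial or zero. By (\ref{tangent}), we obtain
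\[ c_1(p_!(\E'\otimes\E'))=c_1(T_M|_F)=0. \]
The Lie algebra bundles in Proposition \ref{maps} are self-dual, so their first Chern classes vanish. Therefore
\[ c_1(T_F)=\tfrac12c_1\bigl(p_!(\E'\otimes\E'\mp\psi^2\E')\bigr)=\pm3\lambda, \]
where the upper sign corresponds to the orthogonal type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}, except for (2)]
If $k=0$, then $M$ is a point, and it belongs to $Y(S)$ by Proposition \ref{linear}. If $k\geq1$, then $Y(S)$ is a connected Fano manifold of dimension $4k$ by Propositions \ref{connected} and \ref{canonical}. The Picard group of a Fano manifold embeds in its rational cohomology, so $-K_{Y(S)}=3\lambda$. In both cases, Proposition \ref{maps} gives the statement on spinor maps.
\end{proof}

\section{Cubic fourfolds and their lines}
In this section, we assume $k=1$. We complete the proof of Theorem \ref{main1} and prove Theorem \ref{main2}.

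\begin{proof}[Proof of Theorem \ref{main1} (2)]
Put $X:=X(S)$. The sum and the difference of the two generators of $A$ are $v^\vee$ and $-u$. So $\theta$ identifies $A^\perp$ with $\lambda^\perp\subset H^2(M,\ZZ)$. Since $X$ contains no plane, Theorem \ref{eightfold} gives a Hodge isometry $\lambda^\perp\simeq\lambda_X^\perp$.

A vector of square two and divisibility two spans an orthogonal direct summand. Hence we obtain a Hodge isometry
\[ H^2(M,\ZZ)\iso H^2(Z(X),\ZZ) \]
which sends $\lambda$ to $\lambda_X$. As these classes are ample, it preserves the natural orientations. For the $K3^{[4]}$-type, every orientation preserving isometry is a parallel transport operator \cite[Section 9]{Mar2}. By the Torelli theorem \cite[Theorem 1.3]{Mar2}, our isometry is induced by an isomorphism $M\simeq Z(X)$.

By (\ref{reflection}), this isomorphism identifies the two involutions. So $X$ is isomorphic to a component of $\Fix(\tau)$. By Proposition \ref{canonical}, the component of symplectic type is not Fano. Therefore $X\simeq Y(S)$.
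\end{proof}

Since $-K_X=3\lambda$, the restriction of $\mathcal L$ to $X\simeq Y(S)$ is the hyperplane bundle.

\begin{proof}[Proof of Theorem \ref{main2}]
By Proposition \ref{linear}, the morphism $\PP(P_Q)\to X\subset\PP^5$ pulls $\OO(1)$ back to $\OO(1)$. So it is a linear embedding. We have $\dim P_Q\geq2$, and $X$ contains no plane. Hence $\dim P_Q=2$, and the image is a line $\ell_Q$.

By (\ref{euler}), it follows that $\Lambda^2H^0(Q)\to H^0(\Lambda^2Q)$ is injective and $H^1(\Lambda^2Q)=0$ for every $Q$. So the spaces $P_Q$ form a vector bundle over the base of any family of bundles $Q$. Thus $Q\mapsto\ell_Q$ is a morphism $M(n+1,H,n)\to F(X)$.

The restriction of the universal bundle of Lemma \ref{universal} to $S\times\ell_Q$ is the bundle (\ref{family}), up to a twist by a line bundle on $\ell_Q$. The twist is determined by the splitting type along $\{x\}\times\ell_Q$. For the bundle $\E$ in (\ref{family}), the pushforward of $\E\otimes\OO(-1)$ to $S$ is $Q$. So $\ell_Q$ determines $Q$. An injective morphism between smooth connected projective fourfolds is an isomorphism.
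\end{proof}

\begin{rem}
The conclusions of Proposition \ref{kernel}, together with the slope stability of $E$, are open conditions on the relative moduli space, which is projective over the moduli of polarized K3 surfaces. So they hold for all $(S,H)$ in a Zariski open set containing the surfaces of Picard number one. Remove the surfaces for which $A^\perp$ lies on a Hassett divisor of discriminant $2$, $6$ or $8$. On the remaining open set, the proof of Theorem \ref{main1} (2) applies, the sign in Lemma \ref{lambda} being determined by continuity. For these $(S,H)$, the group $\Aut(S,h)$ of automorphisms fixing the class $h$ of $H$ acts on the cubic fourfold simply by composition with spinor maps. Compare \cite[Theorem 1.4]{Ou2}, where such an action is obtained from Torelli theorems.
\end{rem}

\section{Brill-Noether loci and stable birational types}
In this section, $k$ is arbitrary, and we prove Theorem \ref{main3}. The passage between rank two bundles on a curve and sheaves on a K3 surface follows Mukai's program \cite{Muk3}, \cite{ABS}.

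For $E\in Y(S)$, the fibers of $K_E$ lie in one of the two families of maximal isotropic subspaces of $H^0(E)$. Let $T$ be the variety of pairs $(E,L)$, where $E\in Y(S)$ and $L\subset H^0(E)$ belongs to the other family. Since $r$ is odd, the intersection of $L$ with any fiber of $K_E$ has even dimension.

\begin{lem}\label{product}
The variety $T$ is birational to $Y(S)\times\PP^{r(r-1)/2}$.
\end{lem}
\begin{proof}
By Lemma \ref{universal}, the generic fiber of $\V$ is a quadratic space over the function field of $Y(S)$. It contains the maximal isotropic subspace $\K_x$, so it is hyperbolic. Both families of maximal isotropic subspaces of a hyperbolic space are rational varieties of dimension $r(r-1)/2$.
\end{proof}

Fix $(E,L)\in T$, and let $f:S\to\OG$ be the spinor map of $E$. We recall some standard facts on the Schubert variety
\[ D_L:=\{K\in\OG\mid K\cap L\neq0\}. \]
It is a divisor in $|\OO(1)|$. The locus where $\dim(K\cap L)\geq4$ has codimension six in $\OG$. Away from this locus, $D_L$ is smooth with normal bundle $\Lambda^2(K\cap L)^*$.

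Let $U\subset T$ be the open set of pairs such that $C:=f^{-1}(D_L)$ is a smooth curve and $f(S)$ misses the locus of codimension six. By Kleiman's transversality theorem, $U$ is not empty.

\begin{prop}\label{curve}
For $(E,L)\in U$, there is an exact sequence
\begin{equation}\label{LM}
0\to L\otimes\OO_S\to E\to G\to0
\end{equation}
with $(C,G)\in B(S)$.
\end{prop}
\begin{proof}
The map $L\otimes\OO_S\to E\simeq K_E^\vee$ is an isomorphism outside $C\in|H|$, and it has corank two along $C$. Its determinant is a section of $\OO_S(2H)$, so it vanishes on $C$ to order exactly two. Locally, after splitting off an invertible block, the map is therefore the equation of $C$ times an invertible $2\times2$ matrix. So its cokernel $G$ is the rank two bundle on $C$ with fibers $(K_{E,y}\cap L)^*$. By the description of the normal bundle of $D_L$, we have $\det G\simeq\OO_C(C)\simeq\omega_C$. From (\ref{LM}), we get $h^0(G)=r$.

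Suppose that $G$ has a line subbundle of degree at least $g-1$. Its preimage $E'\subset E$ is generically generated by $L$, and $v(E')=(r,H,s)$ with $s\geq r$. Let $E_1\subset E'$ be the first term of the slope Harder-Narasimhan filtration. By Lemma \ref{generated} (1), we have $c_1(E_1)=H$ and $E'/E_1\simeq\OO_S^{\oplus j}$ for some $j\geq0$. So $E_1$ is stable with
\[ v(E_1)=(r-j,H,s-j). \]
The stability of $E$ gives $r-j\geq n+1$. Then $s-j\geq n+1$, which contradicts Lemma \ref{primitive}. Hence $G$ is stable.
\end{proof}

Conversely, let $(C,G)\in B(S)$. We have $h^1(G)=r$ and $\Ext^1(G,\OO_S)\simeq H^1(G)^*$. So there is a universal extension
\[ 0\to H^1(G)\otimes\OO_S\to E_G\to G\to0, \]
and $v(E_G)=v$. Note that any sequence of the form (\ref{LM}) with $E\in M$ is the universal extension of $G$. Indeed, $H^1(E)=H^2(E)=0$, so the connecting map $H^1(G)\to L$ is an isomorphism.

\begin{prop}\label{inverse}
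If $E_G$ is stable, then $E_G\in\Fix(\tau)$, and the subspace $L_G:=H^1(G)$ of $H^0(E_G)$ is isotropic.
\end{prop}
\begin{proof}
Put $E=E_G$, $L=L_G$ and $V=H^0(E)$. The dual of (\ref{LM}) is
\[ 0\to E^\vee\to L^*\otimes\OO_S\to G'\to0,\qquad G':=\mathcal Hom_C(G,\omega_C). \]
Let $L^0\subset V^*$ be the annihilator of $L$. Since $\tau(E)=(V^*\otimes\OO_S)/E^\vee$, we obtain an exact sequence
\[ 0\to L^0\otimes\OO_S\to\tau(E)\to G'\to0. \]
As $\tau(E)\in M$, this is the universal extension of $G'$. The isomorphism $\det G\simeq\omega_C$ gives $G\simeq G'$. It lifts to an isomorphism $E\simeq\tau(E)$ which sends $L$ to $L^0$. This means that $b_E$ vanishes on $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Since $h^1(G)$ is constant on the reduced space $B(S)$, the sheaves $E_G$ form a flat family \'etale locally on $B(S)$. So the locus where $E_G$ is stable is open. By Proposition \ref{inverse}, this locus maps to $\Fix(\tau)$. Let $B^\circ$ be the preimage of $Y(S)$. It is open in $B(S)$.

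For $(C,G)\in B^\circ$, the map $L_G\otimes\OO_S\to E_G$ is generically an isomorphism, so $(E_G,L_G)\in T$. It has corank two along the smooth curve $C$. The divisor $f^{-1}(D_{L_G})\in|H|$ is supported on $C$, hence equal to $C$. Thus $(E_G,L_G)\in U$. This gives a morphism $B^\circ\to U$, and Proposition \ref{curve} gives its inverse.

So the closure of $B^\circ$ is an irreducible component of $B(S)$. It is birational to $Y(S)\times\PP^{r(r-1)/2}$ by Lemma \ref{product}. Since $4g-3=r^2+4k$, its dimension is
\[ 4k+\frac{r(r-1)}2=4g-3-\frac{r(r+1)}2. \qedhere \]
\end{proof}

Cubic fourfolds are unirational, so we obtain the following.

\begin{cor}
If $k=0$, then $B^\circ$ is rational. If $k=1$, then $B^\circ$ is unirational, and it is stably rational if and only if $X(S)$ is stably rational.
\end{cor}

\begin{eg}
Let $(n,k)=(2,1)$. Then $S$ has genus $8$, and $X(S)$ has discriminant $14$. By Theorem \ref{main1}, $X(S)$ parametrizes the spinor maps from $S$ to the spinor tenfold $\OG(5,10)$. Since $X(S)$ is rational \cite{BD}, \cite{KT}, the variety $B^\circ$ of rank two bundles with five sections is rational of dimension $14$.
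\end{eg}

\begin{eg}
For $(n,k)=(3,1)$ and $(4,1)$, the genera are $14$ and $22$, and the discriminants are $26$ and $42$. These cubic fourfolds are rational by \cite{RS1}, \cite{RS2} and \cite{KT}. So $B^\circ$ is rational, of dimension $25$ and $40$ respectively. On the other hand, if $n$ is large and $S$ is very general, the moduli space $Y(S)\simeq X(S)$ of spinor maps is irrational by \cite{OAI}.
\end{eg}

\end{document}
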